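\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\poly}{poly}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Offline}{\textup{\texttt{Offline}}}
\newcommand{\Trim}{\textup{\texttt{Trim}}}

\begin{document}
\title{A Tree of Sieves: Optimal Polynomial Time Semi-Streaming Algorithm for Submodular Maximization under a Cardinality Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
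We study the maximization of a non-negative, not necessarily monotone, submodular function under a cardinality constraint, in a single pass over an adversarially ordered stream. Alaluf and Feldman (2019) gave a polynomial time semi-streaming $4.282$-approximation for this problem. The best ratio known today is about $3.16$. It comes from a reduction of Alaluf et al.\ (2020), which adds $1$ to the ratio of any offline algorithm, combined with the offline algorithm of Aggarwal and Du (2026). We show that the optimal ratio is $9/4$. For every constant $\eps>0$, we give a polynomial time $(9/4+\eps)$-approximation algorithm that stores $O(k)$ elements, where $k$ is the cardinality bound. The algorithm replaces the fixed threshold of earlier algorithms with a tree of thresholds of constant size. We also prove, unconditionally, that a single pass algorithm making polynomially many value queries needs memory linear in the length of the stream to achieve $(9/4-\eps)$-approximation. Hence, limiting both time and memory makes the problem strictly harder than limiting either one alone.
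\end{abstract}

\section{Introduction}

A function $f\colon 2^\cN\to\mathbb{R}$ over a ground set $\cN$ of $n$ elements is \emph{submodular} if
\[
 f(A\cup\{u\})-f(A)\geq f(B\cup\{u\})-f(B)
\]
whenever $A\subseteq B\subseteq\cN$ and $u\in\cN\setminus B$. It is \emph{monotone} if adding elements never decreases it. Submodular functions are a standard way to score a summary of a data set, and they stop being monotone once the score penalizes redundancy. Choosing a summary then amounts to maximizing a non-negative submodular function over the sets of size at most $k$. When the data is too large to keep, one would like to do this with a \emph{semi-streaming} algorithm, which reads the elements once, in an arbitrary order, and uses memory that is linear in $k$ up to poly-logarithmic factors. We say that an algorithm has approximation ratio $\rho\geq1$ if the expected value of its output is at least $1/\rho$ times the optimum.

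For monotone functions the problem is settled. The Sieve-Streaming algorithm of Badanidiyuru et al.~\cite{BMKK14}, which keeps the elements whose marginal contribution passes a fixed threshold, achieves $(2+\eps)$-approximation, and Feldman et al.~\cite{FNSZ23} proved that the constant $2$ is optimal. For general non-negative submodular functions, a line of work based on local search reached a ratio of $5.828$~\cite{CGQ15,FKK18}. Alaluf and Feldman~\cite{AF19} then adapted thresholding to this setting, and obtained $4.282$ in polynomial time and $3+\eps$ in super-polynomial time.

The strongest previous result is due to Alaluf, Ene, Feldman, Nguyen and Suh~\cite{AEFNS22}, who turn any offline $\rho$-approximation algorithm into a semi-streaming $(1+\rho+\eps)$-approximation algorithm. With exhaustive search this gives $2+\eps$, in exponential time. In polynomial time it gives $3.494$ with the offline algorithm of Buchbinder and Feldman~\cite{BF24}, and about $3.16$ with the recent algorithm of Aggarwal and Du~\cite{AD26}, whose ratio is slightly below $2.16$. Better offline algorithms can improve this only marginally, since $\rho\geq2.125$ for every algorithm making polynomially many value queries~\cite{AL26,FK26}. Our first result goes well below the resulting barrier of $3.125$.

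\begin{theorem}\label{thm:main}
For every constant $\eps\in(0,1]$, there is a polynomial time, single pass, semi-streaming $(9/4+\eps)$-approximation algorithm for maximizing a non-negative submodular function under a cardinality constraint. The algorithm stores $O(k)$ elements.
\end{theorem}

The dependence on $\eps$ is exponential, unlike in~\cite{AF19,AEFNS22}. The algorithm uses $2^{\poly(1/\eps)}\cdot k$ words of memory and $2^{\poly(1/\eps)}\cdot\poly(n)$ time. Our second result shows that the constant $9/4$ cannot be improved.

\begin{theorem}\label{thm:hard}
For every $\eps\in(0,1]$ there is $\beta>0$ such that the following holds for all integers $k\geq1/\beta$ and $n\geq k/\beta$. No single pass algorithm, even a randomized one, that uses at most $\beta n$ bits of memory and at most $2^{\beta k}$ value queries achieves $(9/4-\eps)$-approximation on all instances with $n$ elements and cardinality bound $k$.
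\end{theorem}

Taking, for example, $k=\lceil\sqrt n\rceil$ shows that a polynomial time algorithm with a constant ratio below $9/4$ needs $\Omega(n)$ memory. Both restrictions in Theorem~\ref{thm:hard} are necessary. Without the bound on the queries one can get $2+\eps$~\cite{AEFNS22}, and without the bound on the memory one can get $2.16$~\cite{AD26}.

Let us explain where $9/4$ comes from. Split an optimal solution $OPT$ into the part $I$ that the algorithm stores and the part $R$ that it discards. Our main new ingredient is a way to store $O(k)$ elements so that some stored set $S$, which is hardly larger than $R$, has a value that pays for all the marginal contributions of $R$. Up to a small error, this gives
\begin{equation}\label{eq:idea}
 f(S)+f(S\cup I)\geq f(OPT)\enspace.
\end{equation}
We then extend $S$ offline. The recent offline method of Aggarwal and Lu~\cite{AL26} recovers a $4/9$ fraction of the optimum, and its analysis also yields a $4/9$ fraction of the value of the empty set. When it is applied to $X\mapsto f(S\cup X)$, these are the two terms of~\eqref{eq:idea}.

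To find $S$, we let the threshold vary along the stream. The right way to vary it depends on when the unknown elements of $R$ arrive. We show that it suffices to change the threshold each time a bucket of $\Theta(k)$ elements fills up. This leaves only constantly many threshold sequences, and we run all of them in a tree. Trees that branch on rounded marginal values were used earlier, for monotone functions, by Garg et al.~\cite{GKRS20}. Their tree branches after every element, and so its size is exponential in $k$. As in~\cite{AEFNS22}, we handle non-monotonicity by keeping several disjoint copies of the data structure.

For Theorem~\ref{thm:hard} we combine two known sources of hardness. The stream opens with a variant of the monotone instance of~\cite{FNSZ23}, which is hard for algorithms with little memory. It ends with a hidden cut, which is hard for algorithms making few queries~\cite{FMV11,Von13}. The way the two parts are coupled is modeled on the offline instances of Oveis Gharan and Vondr\'ak~\cite{OV11} and Qi~\cite{Qi22}.

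\subsection{Additional Related Work}

In the offline setting, the greedy algorithm achieves the optimal ratio of $e/(e-1)$ for monotone functions under a cardinality constraint~\cite{NWF78,NW78}. For non-monotone functions, the fraction of the optimum obtainable in polynomial time stood at $0.401$~\cite{BF24} until it was raised to $4/9$~\cite{AL26} and then above $0.463$~\cite{AD26}. The corresponding upper bound was lowered from $0.478$~\cite{OV11,Qi22} to below $0.471$~\cite{AL26,FK26}. Without a constraint, the double greedy algorithm~\cite{BFNS15} obtains half of the optimum, which is the best possible~\cite{FMV11}.

Streaming submodular maximization has also been studied under matroid constraints~\cite{CK15,CGQ15,FKK18,FLNSZ21} and under random arrival order~\cite{LRVZ21,BFLS26}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $f\colon2^\cN\to\mathbb{R}_{\geq0}$ is submodular, $1\leq k\leq n$, and $OPT$ maximizes $f$ among the sets of size at most $k$. Our algorithm accesses $f$ through a value oracle, which it applies only to sets of elements that it currently holds (these sets may have more than $k$ elements). An element or a number occupies one word of memory, and arithmetic takes unit time.

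We write $f(u\mid A)=f(A\cup\{u\})-f(A)$, and use two immediate consequences of submodularity. First, for all sets $A$ and $B$,
\begin{equation}\label{eq:upper}
 f(A\cup B)\leq f(A)+\sum_{u\in B\setminus A}f(u\mid A)\enspace.
\end{equation}
Second, if $u_1,\dots,u_t$ are distinct and $\Delta_i=f(u_i\mid\{u_1,\dots,u_{i-1}\})$, then
\begin{equation}\label{eq:lower}
 f(\{u_i: i\in J\})\geq f(\varnothing)+\sum_{i\in J}\Delta_i
 \qquad\text{for every }J\subseteq\{1,\dots,t\}\enspace.
\end{equation}
For $A=\{u_1,\dots,u_t\}$, let $\Trim(A)$ consist of the $\min\{k,t\}$ elements with the largest values $\Delta_i$. If $t>k$, then~\eqref{eq:lower} gives $f(\Trim(A))\geq f(\varnothing)+\frac kt(f(A)-f(\varnothing))\geq\frac kt f(A)$. This proves the following.

\begin{observation}\label{obs:trim}
If $K\geq k$ and $|A|\leq K$, then $|\Trim(A)|\leq k$ and $f(\Trim(A))\geq\frac kK\cdot f(A)$.
\end{observation}

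The next lemma limits the damage that a random set can do to a non-negative submodular function.

\begin{lemma}[Lemma 2.2 of~\cite{BFNS14}]\label{lem:sample}
If $g$ is non-negative and submodular, and $A$ is a random set containing each element with probability at most $q$ (with arbitrary dependencies), then $\E[g(A)]\geq(1-q)\cdot g(\varnothing)$.
\end{lemma}

\begin{corollary}\label{cor:disjoint}
If $Z_1,\dots,Z_h$ are pairwise disjoint, then $f(Z_j\cup OPT)\geq(1-1/h)\cdot f(OPT)$ for some $j$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:sample} to $g(A)=f(A\cup OPT)$ and a uniformly random set among $Z_1,\dots,Z_h$.
\end{proof}

Finally, we need an offline algorithm. The method behind the next proposition is due to Aggarwal and Lu~\cite{AL26}. Since the term $g(\varnothing)$ is essential for us, we give a full proof in Appendix~\ref{app:offline}.

\begin{proposition}\label{prop:offline}
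There is a randomized algorithm $\Offline(g,\kappa,h)$ that gets a non-negative submodular function $g$ over $d$ elements and integers $\kappa\geq0$ and $h\geq1$, runs in $\poly(d,h)$ time and $O(d+1)$ words, and outputs a set $X$ of size at most $\kappa$ such that
\[
 \E[g(X)]\geq\frac49\Big(1-\frac1h\Big)\cdot\big[g(O)+g(\varnothing)\big]
 \qquad\text{for every set $O$ of size at most $\kappa$}\enspace.
\]
\end{proposition}

\section{Our Algorithm}\label{sec:alg}

This section presents our algorithm (Algorithm~\ref{alg:main}) under two simplifying assumptions. The algorithm has an integer accuracy parameter $h\geq10$. We assume that $k\geq h^4$, and that we are given a number $\tau>0$ with $f(OPT)\leq\tau\leq2f(OPT)$. Both assumptions are removed in Appendix~\ref{app:tau}. Set
\[
 L=h^2,\qquad D=4h^4,\qquad m=\Big\lfloor\frac k{h^4}\Big\rfloor,\qquad
 \delta=\frac\tau{hk},\qquad K=\Big\lfloor k+\frac{5k}h\Big\rfloor\enspace,
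\]
and note that $k/(2h^4)\leq m\leq k/h^4$.

A \emph{sieve tree} is a complete $L$-ary tree of depth $D$. The children of every internal node have the \emph{levels} $1,\dots,L$, and we denote the level of a node $\nu$ by $\ell(\nu)$. Every node $\nu$ has a \emph{bucket} $B_\nu$, which is initially empty. We denote by $C_\nu$ the union of the buckets on the path from the root to $\nu$, including $B_\nu$. A non-root node is \emph{full} when its bucket has $m$ elements. The bucket of the root stays empty, and the root is considered full from the start. A node is \emph{open} if its parent is full and it is not.

When an element $u$ is offered to a sieve tree, every open node $\nu$ with $f(u\mid C_\nu)\geq\ell(\nu)\cdot\delta$ adds $u$ to its bucket. Nodes that become open as a result do not get to see $u$. If no node takes $u$, then the tree \emph{rejects} it. The algorithm keeps $h$ sieve trees, and offers each element to one tree after another until some tree takes it. Thus, different trees hold disjoint sets of elements.

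When the stream ends, the algorithm tries every combination of one path and at most $D$ additional buckets from the same tree. From each such combination it builds a set $S$, which it extends offline and then trims to size $k$.

\begin{algorithm}[ht]
\caption{\texttt{Tree of Sieves} $(h,\tau)$}\label{alg:main}
\DontPrintSemicolon
Create $h$ sieve trees with empty buckets.\;
\For{each arriving element $u$}{
 \For{$j=1$ \KwTo $h$}{
  \For{each node $\nu$ of tree $j$ that was open just before $u$ arrived}{
   \lIf{$f(u\mid C_\nu)\geq\ell(\nu)\cdot\delta$}{add $u$ to $B_\nu$.}
  }
  \lIf{some node of tree $j$ took $u$}{proceed to the next element.}
 }
}
Let $P$ be the union of all the buckets of all the trees.\label{line:post}\;
\For{each tree, each node $\nu$ of it, and each set $\cA$ of at most $D$ nodes of it}{
 Let $Z\gets C_\nu\cup\bigcup_{\nu'\in\cA}B_{\nu'}$ and $S\gets C_\nu$.\;
 \If{$|Z|\leq K$}{
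  \For{each $u\in Z\setminus C_\nu$}{
   \lIf{$f(u\mid S)\geq0$}{add $u$ to $S$.\label{line:prune}}
  }
  Let $X\gets\Offline(g,K-|S|,h)$, where $g(A)=f(S\cup A)$ for $A\subseteq P\setminus S$.\;
  Make $\Trim(S\cup X)$ a candidate solution.\;
 }
}
\Return the candidate solution of largest value.
\end{algorithm}

We start with the resources used by the algorithm. Let $M\leq L^{D+1}=2^{O(h^4\log h)}$ be the number of nodes in a sieve tree.

\begin{observation}\label{obs:space}
Algorithm~\ref{alg:main} uses $O(hMk)$ words of memory and $2^{\poly(h)}\cdot\poly(n)$ time.
\end{observation}
\begin{proof}
There are $hM$ buckets, each of size at most $m\leq k$, and an arriving element causes $O(hM)$ queries. The final loop has at most $hM(M+1)^D$ iterations. They can reuse the same memory, because only the best candidate has to be kept.
\end{proof}

We turn to the approximation ratio. From now on, $B_\nu$ and $C_\nu$ denote the final contents of these sets. Let $n_\ell(\nu)$ be the number of elements in the buckets of level $\ell$ on the path from the root to $\nu$.

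\begin{observation}\label{obs:path}
For every node $\nu$, the buckets on the path to $\nu$ are disjoint, $f(C_\nu)\geq\delta\sum_{\ell=1}^L\ell\cdot n_\ell(\nu)$, and $n_L(\nu)\leq k/h$.
\end{observation}
\begin{proof}
The nodes of the path are open during disjoint consecutive parts of the stream. Hence, their buckets are disjoint, and an element in a bucket of level $\ell$ has a marginal contribution of at least $\ell\delta$ to the set of elements of $C_\nu$ that arrived before it. Adding up these contributions gives the bound on $f(C_\nu)$. If $n_L(\nu)>k/h$, pick $\lfloor k/h\rfloor+1\leq k$ elements from the buckets of level $L$ on the path. By~\eqref{eq:lower}, their value exceeds $(k/h)\cdot L\delta=\tau\geq f(OPT)$, a contradiction.
\end{proof}

The next lemma is the heart of the analysis. It finds, for any small set $R$ of rejected elements, a path whose value pays for the marginal contributions of $R$. The proof walks down the tree while keeping a stock of elements of each level. An element of $R$ that is rejected at level $\ell$ is paid for by a stocked element of level $\ell-1$. The difficulty is that a single bucket may stay open while more elements of $R$ go by than the stock can pay for. In that case we do not enter the node. We only put its bucket aside, as evidence that these elements have small marginal contributions. This is cheap precisely because the bucket serves many elements.

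\begin{lemma}\label{lem:key}
Fix one of the trees, and let $R$ be a set of at most $k$ elements that were offered to this tree and rejected by it. Then the tree has a node $\nu$ and a set $\cA$ of at most $D$ nodes such that $Z=C_\nu\cup\bigcup_{\nu'\in\cA}B_{\nu'}$ satisfies
\[
 |Z|\leq|R|+\frac{5k}h\qquad\text{and}\qquad\sum_{u\in R}f(u\mid Z)\leq f(C_\nu)+\frac\tau h\enspace.
\]
\end{lemma}
\begin{proof}
We describe a process that \emph{settles} each element of $R$ at some level. It maintains a full node $\nu$, a set $\cA$ of nodes, and the set $Q\subseteq R$ of unsettled elements. Initially, $\nu$ is the root, $\cA=\varnothing$ and $Q=R$. Let $r_\ell$ be the number of elements settled so far at level $\ell$, and define the \emph{stock} of each level $1\leq\ell<L$ as
\[
 s_\ell=n_\ell(\nu)-r_{\ell+1}\enspace.
\]
As long as $Q\neq\varnothing$, the process makes the following step. Let $\ell$ be the smallest level below $L$ with $s_\ell<hm$, or let $\ell=L$ if there is no such level. Let $\nu'$ be the child of $\nu$ of level $\ell$, and let $Q'$ be the set of elements of $Q$ that arrived while $\nu'$ was open.
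\begin{itemize}
\item \emph{Advance.} If $\nu'$ is full at the end of the stream and $|Q'|\leq hm$, settle all of $Q'$ at level $\ell$, and replace $\nu$ with $\nu'$.
\item \emph{Stay.} Otherwise, settle any $\min\{hm,|Q'|\}$ elements of $Q'$ at level $\ell$, add $\nu'$ to $\cA$, and leave $\nu$ unchanged.
\end{itemize}

We claim that the process maintains two invariants:
\begin{enumerate}
\item[(i)] every element of $Q$ arrived after $\nu$ became full;
\item[(ii)] $0\leq s_\ell\leq(h+1)m$ for every $\ell<L$.
\end{enumerate}
Both hold initially. A stay step clearly preserves~(i). So does an advance step, because $\nu'$ is open from the moment $\nu$ becomes full until it becomes full itself, and all the elements of $Q$ from this period are settled. For~(ii), consider a step of level $\ell$. The only stock that can increase is $s_\ell$ (if $\ell<L$). It was below $hm$, and it increases by at most $m$. The only stock that can decrease is $s_{\ell-1}$ (if $\ell>1$). It was at least $hm$ by the choice of $\ell$, and it decreases by at most $hm$.

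By~(ii) and Observation~\ref{obs:path}, at all times
\begin{equation}\label{eq:size}
 |C_\nu|=\sum_{\ell=1}^{L-1}(r_{\ell+1}+s_\ell)+n_L(\nu)\leq|R|+h^2(h+1)m+\frac kh\leq|R|+\frac{3k}h\enspace.
\end{equation}
The last expression is below $2k\leq Dm$, whereas the path to a full leaf holds $Dm$ elements. Thus, $\nu$ is never a leaf, and the child $\nu'$ always exists. In particular, there are fewer than $D$ advance steps.

Consider now a stay step. Either $|Q'|>hm$, or $\nu'$ never becomes full, in which case $Q'=Q$ by~(i). Therefore, the step settles $hm$ elements or ends the process. It follows that the process terminates, and that
\[
 |\cA|\leq\frac k{hm}+1\leq2h^3+1\leq D\enspace.
\]
The buckets of $\cA$ hold at most $m|\cA|\leq k/h+m\leq2k/h$ elements. Together with~\eqref{eq:size}, this proves the bound on $|Z|$ for the final $\nu$ and $\cA$.

It remains to bound the marginal contributions. Suppose that $u\in R$ was settled at level $\ell$, in a step that considered the child $\nu'$. Whichever kind of step this was, $C_{\nu'}\subseteq Z$. The node $\nu'$ was open when $u$ arrived and did not take it, so the marginal contribution of $u$ to some subset of $C_{\nu'}$ is below $\ell\delta$. Since $u\notin Z$, submodularity gives $f(u\mid Z)<\ell\delta$. By~(ii), $r_{\ell+1}\leq n_\ell(\nu)$ for every $\ell<L$, and hence
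\[
 \sum_{u\in R}f(u\mid Z)\leq\delta\sum_{\ell=1}^L\ell\cdot r_\ell
 =\delta|R|+\delta\sum_{\ell=1}^{L-1}\ell\cdot r_{\ell+1}
 \leq\frac\tau h+\delta\sum_{\ell=1}^{L-1}\ell\cdot n_\ell(\nu)
 \leq\frac\tau h+f(C_\nu)\enspace,
\]
where the last inequality is from Observation~\ref{obs:path}.
\end{proof}

Let $I=OPT\cap P$ and $R=OPT\setminus P$. We can now prove the formal version of Inequality~\eqref{eq:idea}.

\begin{lemma}\label{lem:seed}
Some iteration of the final loop of Algorithm~\ref{alg:main} calls $\Offline$ with a set $S$ such that $|S|+|I|\leq K$ and $f(S)+f(S\cup I)\geq(1-3/h)\cdot f(OPT)$.
\end{lemma}
\begin{proof}
Every element of $R$ was offered to all the trees and rejected by all of them. Applying Lemma~\ref{lem:key} to each tree gives $h$ pairwise disjoint sets. By Corollary~\ref{cor:disjoint}, one of them, which we denote by $Z$, obeys $f(Z\cup OPT)\geq(1-1/h)\cdot f(OPT)$. Consider the iteration of the node $\nu$ and the set $\cA$ that define $Z$. The integer $|Z|+|I|$ is at most $|OPT|+5k/h$, and thus at most $K$. So this iteration builds a set $S\subseteq Z$, and $|S|+|I|\leq K$.

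Line~\ref{line:prune} never decreases $f(S)$, so $f(S)\geq f(C_\nu)$. Every element of $Z\setminus S$ had a negative marginal contribution to a subset of $S$, so submodularity and~\eqref{eq:upper} give $f(Z\cup I)\leq f(S\cup I)$. Since $R$ is disjoint from $Z\cup I$, we get
\begin{align*}
 (1-1/h)\cdot f(OPT)\leq f(Z\cup I\cup R)
 &\leq f(Z\cup I)+\sum_{u\in R}f(u\mid Z)\\
 &\leq f(Z\cup I)+f(C_\nu)+\frac\tau h
 \leq f(S\cup I)+f(S)+\frac\tau h\enspace.
\end{align*}
The lemma follows because $\tau\leq2f(OPT)$.
\end{proof}

The next proposition collects the guarantees of this section. Theorem~\ref{thm:main} is derived from it in Appendix~\ref{app:tau}.

\begin{proposition}\label{prop:known}
If $k\geq h^4$ and $0<f(OPT)\leq\tau\leq2f(OPT)$, then Algorithm~\ref{alg:main} outputs a feasible set whose expected value is at least $\frac49(1-9/h)\cdot f(OPT)$. It uses $2^{\poly(h)}\cdot k$ words and $2^{\poly(h)}\cdot\poly(n)$ time.
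\end{proposition}
\begin{proof}
All the candidates are feasible, and the resource bounds are those of Observation~\ref{obs:space}. In the iteration given by Lemma~\ref{lem:seed}, the function $g$ is non-negative and submodular, and $|I\setminus S|\leq K-|S|$. Proposition~\ref{prop:offline} with $O=I\setminus S$ yields
\[
 \E[f(S\cup X)]\geq\frac49\Big(1-\frac1h\Big)\big[f(S\cup I)+f(S)\big]
 \geq\frac49\Big(1-\frac1h\Big)\Big(1-\frac3h\Big)\cdot f(OPT)\enspace.
\]
By Observation~\ref{obs:trim}, trimming retains at least a $k/K\geq1-5/h$ fraction of this value. Finally, $(1-1/h)(1-3/h)(1-5/h)\geq1-9/h$.
\end{proof}

\section{Inapproximability}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. Let us first specify the model. Every element arrives with an identifier of $O(\log n)$ bits, and the algorithm must always output the identifiers of at most $k$ elements of the stream. Only the memory carried from one arrival to the next is limited, and random bits are free. The algorithm may query any set of elements that have already arrived, by naming their \emph{positions} in the stream. It does not need to have stored these elements, so this is more generous than the oracle access used in Section~\ref{sec:alg}.

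Let $p\geq2$ be an integer that depends only on $\eps$, and set $\gamma=p^{-1/2}$ and $r=\lfloor k/p\rfloor$. The constant $\beta$ is chosen small enough as a function of $p$. In particular, we may assume $r\geq p$, and so $pr\leq k\leq(p+1)r$. The stream consists of blocks $V_1,\dots,V_{p-1},W$, in this order, where $|W|=2r$ and $|V_i|\geq n/(2p)\geq r$ for every $i$. The instance is determined by the following independent and uniformly random choices.
\begin{itemize}
\item A \emph{hidden} set $H_i\subseteq V_i$ of size $r$ for every $i$. We write $H=\bigcup_iH_i$.
\item A partition of $W$ into two sets $W_1$ and $W_2$ of size $r$.
\item A \emph{tag} of $p^2$ bits for every element. The identifier of an element consists of its position and its tag. Tags do not affect the objective function.
\end{itemize}

We first define the monotone part of the objective. It is a variant of the construction of~\cite{FNSZ23} in which each block hides $r$ elements rather than one. Let $a_i=\sqrt{1-i/p}$ for $0\leq i\leq p$. For $1\leq i\leq p-1$, let
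\[
 \lambda_i=\ln\frac{a_{i-1}}{a_i}=\frac12\ln\Big(1+\frac1{p-i}\Big)\leq\frac1{2(p-i)},\qquad
 \theta_i=e^{-\lambda_i/r},\qquad
 q_i(S)=\prod_{j=1}^i\theta_j^{|S\cap(V_j\setminus H_j)|}\enspace,
\]
and define
\begin{equation}\label{eq:c}
 c(S)=1-\sum_{i=1}^{p-1}q_i(S)\cdot\big(a_{i-1}\theta_i^{|S\cap H_i|}-a_i\big)-a_{p-1}\cdot q_{p-1}(S)\enspace.
\end{equation}

\begin{lemma}\label{lem:c}
The function $c$ has the following properties.
\begin{enumerate}
\item[(a)] It is monotone and submodular, takes values in $[0,1]$, and obeys $c(\varnothing)=0$ and $c(H)=1-\gamma$.
\item[(b)] Its restriction to subsets of $V_1\cup\dots\cup V_i$ does not depend on $H_i,\dots,H_{p-1}$.
\item[(c)] Every set $S$ of size at most $k$ obeys $c(S)\leq\frac12+2\gamma+\frac{|S\cap H|}{2r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the class of non-negative, non-increasing set functions whose negation is submodular. It is closed under sums. It is also closed under products, because for $u\notin S$ and $S'=S\cup\{u\}$,
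\[
 \phi(S)\psi(S)-\phi(S')\psi(S')=\phi(S)\big[\psi(S)-\psi(S')\big]+\psi(S')\big[\phi(S)-\phi(S')\big]\enspace,
\]
and all four factors on the right are non-negative and non-increasing in $S$. The class contains the non-negative constants and the functions $\theta^{|S\cap A|}$ for $\theta\in(0,1)$. It also contains $a_{i-1}\theta_i^{|S\cap H_i|}-a_i$, which is non-negative since $a_{i-1}\theta_i^r=a_i$. Hence it contains $1-c$, so $c$ is monotone, submodular and at most $1$. Substitution gives $c(\varnothing)=0$ and $c(H)=1-a_{p-1}=1-\gamma$.

(b) If $S\subseteq V_1\cup\dots\cup V_i$, then $q_j(S)=q_i(S)$ for all $j>i$. The terms of the sum in~\eqref{eq:c} with index above $i$, together with $a_{p-1}q_{p-1}(S)$, then telescope to $a_iq_i(S)$. Adding the term of index $i$ gives
\[
 a_{i-1}\cdot q_i(S)\cdot\theta_i^{|S\cap H_i|}=a_{i-1}\cdot q_{i-1}(S)\cdot\theta_i^{|S\cap V_i|}\enspace,
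\]
where $q_0=1$. This expression and the terms of smaller index involve only $H_1,\dots,H_{i-1}$.

(c) The last computation shows that $c(\{u\})=a_{i-1}(1-\theta_i)\leq\lambda_i/r\leq1/(2r)$ for $u\in V_i$. By submodularity, it therefore suffices to prove $c(S)\leq1/2+2\gamma$ when $S\cap H=\varnothing$. Let $y_j=|S\cap V_j|/r$, so that $\sum_jy_j\leq p+1$. The inequality $e^t\geq1+t$ gives
\[
 q_i(S)=a_i\exp\Big(-\ln a_i-\sum_{j\leq i}\lambda_jy_j\Big)\geq a_i(1-\ln a_i)-a_i\sum_{j\leq i}\lambda_jy_j\enspace.
\]
Dropping the last term of~\eqref{eq:c}, we obtain
\[
 1-c(S)\geq\sum_{i=1}^{p-1}(a_{i-1}-a_i)\,a_i(1-\ln a_i)-\sum_{j=1}^{p-1}y_j\lambda_j\sum_{i=j}^{p-1}(a_{i-1}-a_i)\,a_i\enspace.
\]
The function $t(1-\ln t)$ increases from $0$ to $1$ on $[0,1]$, and its integral is $3/4$. The first sum above is its lower Riemann sum for the partition $0=a_p<\dots<a_0=1$, whose intervals have length at most $\gamma$. So this sum is at least $3/4-\gamma$. In the second sum, the coefficient of $y_j$ is at most
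\[
 \lambda_j\int_{a_{p-1}}^{a_{j-1}}t\,dt=\lambda_j\cdot\frac{p-j}{2p}\leq\frac1{4p}\enspace.
\]
Altogether, $1-c(S)\geq3/4-\gamma-(p+1)/(4p)\geq1/2-2\gamma$.
\end{proof}

Next we attach the cut. Given a set $S$, let $x=|S\cap W_1|/r$, $y=|S\cap W_2|/r$ and $z=(x+y)/2$. The objective we have in mind is $(1-xy)\cdot c(S)+\frac12(x+y-2xy)$. To hide the partition of $W$, we replace $xy$ with
\[
 \pi(x,y)=z^2-\tfrac14\big(\max\{|x-y|-\gamma,0\}\big)^2\enspace.
\]
We define
\[
 f(S)=c(S)+z-\pi(x,y)\cdot(1+c(S))
 \qquad\text{and}\qquad
 \bar f(S)=c(S)+z-z^2\cdot(1+c(S))\enspace.
\]
The function $\bar f$ does not depend on the partition of $W$. We call $S$ \emph{balanced} if $|x-y|\leq\gamma$. The two functions agree on balanced sets.

\begin{lemma}\label{lem:f}
The functions $f$ and $\bar f$ are submodular and take values in $[0,2]$. Moreover, $f(OPT)\geq\frac32-2\gamma$, while $\bar f(S)\leq\frac23+2\gamma+\frac{|S\cap H|}{2r}$ for every set $S$ of size at most $k$.
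\end{lemma}
\begin{proof}
We have $0\leq xy\leq\pi\leq z^2\leq z\leq1$, so $f=(1-\pi)c+(z-\pi)$ takes values in $[0,2]$. The function $\pi$ is continuously differentiable, and
\[
 \frac{\partial\pi}{\partial x}=\frac{x+y-\sigma(x-y)}2\enspace,\qquad\text{where }\sigma(t)=\operatorname{sign}(t)\cdot\max\{|t|-\gamma,0\}\enspace.
\]
Since $\sigma$ is non-decreasing and $1$-Lipschitz, this derivative is non-decreasing in both variables. It vanishes at the origin, and so it is non-negative. The same holds for $\partial\pi/\partial y$. Thus, viewed as a set function, $\pi$ has marginals $\pi(u\mid S)$ that are non-negative and non-decreasing in $S$. For $u\notin S$,
\[
 f(u\mid S)=\begin{cases}(1-\pi(x,y))\cdot c(u\mid S)&\text{if }u\notin W\enspace,\\[2pt]
 \frac1{2r}-(1+c(S))\cdot\pi(u\mid S)&\text{if }u\in W\enspace.\end{cases}
\]
By Lemma~\ref{lem:c}(a), both expressions are non-increasing in $S$, so $f$ is submodular. The same argument with $z^2$ in place of $\pi$ (and $\sigma=0$) applies to $\bar f$.

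The set $H\cup W_1$ has $pr\leq k$ elements. For this set, $c=1-\gamma$, $z=1/2$ and $\pi=(1-(1-\gamma)^2)/4\leq\gamma/2$, so its value under $f$ is at least $3/2-2\gamma$. Finally, if $|S|\leq k$, then Lemma~\ref{lem:c}(c) gives
\[
 \bar f(S)=(1-z^2)\cdot c(S)+z-z^2\leq\Big(\frac12+z-\frac{3z^2}2\Big)+2\gamma+\frac{|S\cap H|}{2r}\enspace,
\]
and the expression in parentheses attains its maximum of $2/3$ at $z=1/3$.
\end{proof}

Fix an algorithm obeying the memory and query bounds of Theorem~\ref{thm:hard}, and fix its random bits. Let $\bar S$ be its output when the objective is $\bar f$, which is a legal objective by Lemma~\ref{lem:f}. The memory bound implies that $\bar S$ has few hidden elements.\footnote{One may instead count stored elements, as is done in~\cite{AF19}: the algorithm keeps at most $\beta n$ elements and may output only elements that it has kept. Then tags are unnecessary. The set kept at the end of $V_i$ is independent of $H_i$ by Lemma~\ref{lem:c}(b), so $\E[|\bar S\cap H_i|]\leq r\beta n/|V_i|$, and Lemma~\ref{lem:hidden} holds for $\beta\leq p^{-3}$.}

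\begin{lemma}\label{lem:hidden}
$\E[|\bar S\cap H|]\leq2r/p$.
\end{lemma}
\begin{proof}
Fix $i$, and denote the tag of $u$ by $\xi_u$. Let $\Sigma$ be the memory state just before the first element following $V_i$ arrives. Let $Y$ consist of $\Sigma$, the sets $H_1,\dots,H_{i-1}$ and the tags outside $V_i$. Let $U=(H_i,\dots,H_{p-1})$. By Lemma~\ref{lem:c}(b), the oracle answers that lead to $\Sigma$ do not depend on $U$. Hence, $U$ is independent of the pair $(Y,(\xi_u)_{u\in V_i})$. On the other hand, $Y$ and $U$ determine the rest of the execution, including the output.

The tags of $V_i$ are independent of each other and of the components of $Y$ other than $\Sigma$. Writing $\mathrm{I}$ for mutual information and $\mathrm{Ent}$ for entropy, both in bits, we get
\[
 \sum_{u\in V_i}\mathrm{I}(\xi_u;Y)\leq\mathrm{I}\big((\xi_u)_{u\in V_i};Y\big)\leq\mathrm{Ent}(\Sigma)\leq|V_i|\enspace,
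\]
where the last inequality holds for small enough $\beta$. To output $u$, the algorithm must produce $\xi_u$, which is a uniform string of $p^2$ bits. For every fixed value of $U$, the output is a function of $Y$, so Fano's inequality gives $\Pr[u\in\bar S\mid U]\leq(\mathrm{I}(\xi_u;Y)+1)/p^2$. Since $U$ determines $H_i$,
\[
 \E[|\bar S\cap H_i|]\leq\sum_{u\in V_i}\frac r{|V_i|}\cdot\frac{\mathrm{I}(\xi_u;Y)+1}{p^2}\leq\frac{2r}{p^2}\enspace.
\]
Summing over $i$ completes the proof.
\end{proof}

It remains to use the query bound, which prevents the algorithm from telling $f$ and $\bar f$ apart.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Consider a fixed set $S$ with $s=|S\cap W|\leq2r$. It is unbalanced only if $|S\cap W_1|$ deviates from its mean $s/2$ by more than $\gamma r/2$. By Hoeffding's inequality for sampling without replacement~\cite{Hoe63}, this has probability at most $2e^{-\gamma^2r/4}\leq2e^{-k/(8p^2)}$.

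The execution on $\bar f$ is independent of the partition of $W$. Thus, the probability that one of its queries, or its output $\bar S$, is unbalanced is at most $2(2^{\beta k}+1)e^{-k/(8p^2)}$. For small enough $\beta$ and $k\geq1/\beta$, this is at most $\gamma/2$. When all these sets are balanced, the execution on $f$ is identical to the execution on $\bar f$, and its output has the value $\bar f(\bar S)$. Otherwise, its output has a value of at most $2$. By Lemmata~\ref{lem:f} and~\ref{lem:hidden}, the expected value obtained on $f$ is therefore at most
\[
 \E[\bar f(\bar S)]+\gamma\leq\frac23+2\gamma+\frac1p+\gamma\leq\frac23+4\gamma\enspace.
\]
This holds for every choice of the random bits. Hence, there is a fixed instance on which the expected value of the output of the randomized algorithm is at most $2/3+4\gamma$. The approximation ratio on this instance is at least $(3/2-2\gamma)/(2/3+4\gamma)$, which exceeds $9/4-\eps$ when $p$ is large enough.
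\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AD26} V. Aggarwal and D. Du. 0.4633-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072, 2026. Another version of this preprint announces the coefficient $2\sqrt3-3\approx0.4641$.
\bibitem{AL26} V. Aggarwal and Y. Lu. Geometry-dependent online and offline approximation for non-monotone DR-submodular maximization. arXiv:2610.00545, 2026.
\bibitem{AEFNS22} N. Alaluf, A. Ene, M. Feldman, H. L. Nguyen and A. Suh. An optimal streaming algorithm for submodular maximization with a cardinality constraint. \emph{Math. Oper. Res.}, 2022. Preliminary version in ICALP 2020. arXiv:1911.12959.
\bibitem{AF19} N. Alaluf and M. Feldman. Making a sieve random: Improved semi-streaming algorithm for submodular maximization under a cardinality constraint. arXiv preprint, June 2019.
\bibitem{BMKK14} A. Badanidiyuru, B. Mirzasoleiman, A. Karbasi and A. Krause. Streaming submodular maximization: Massive data summarization on the fly. In \emph{KDD}, 2014.
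\bibitem{BF24} N. Buchbinder and M. Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. In \emph{STOC}, 2024.
\bibitem{BFLS26} N. Buchbinder, M. Feldman, S. Liu and S. Sarkar. Semi-streaming algorithms for submodular maximization under random arrival order. arXiv:2605.14296, 2026.
\bibitem{BFNS14} N. Buchbinder, M. Feldman, J. Naor and R. Schwartz. Submodular maximization with cardinality constraints. In \emph{SODA}, 2014.
\bibitem{BFNS15} N. Buchbinder, M. Feldman, J. Naor and R. Schwartz. A tight linear time (1/2)-approximation for unconstrained submodular maximization. \emph{SIAM J. Comput.}, 2015.
\bibitem{CCPV11} G. Calinescu, C. Chekuri, M. P\'al and J. Vondr\'ak. Maximizing a monotone submodular function subject to a matroid constraint. \emph{SIAM J. Comput.}, 2011.
\bibitem{CK15} A. Chakrabarti and S. Kale. Submodular maximization meets streaming: Matchings, matroids, and more. \emph{Math. Program.}, 2015.
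\bibitem{CGQ15} C. Chekuri, S. Gupta and K. Quanrud. Streaming algorithms for submodular function maximization. In \emph{ICALP}, 2015.
\bibitem{CVZ10} C. Chekuri, J. Vondr\'ak and R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. In \emph{FOCS}, 2010.
\bibitem{FMV11} U. Feige, V. Mirrokni and J. Vondr\'ak. Maximizing non-monotone submodular functions. \emph{SIAM J. Comput.}, 2011.
\bibitem{FKK18} M. Feldman, A. Karbasi and E. Kazemi. Do less, get more: Streaming submodular maximization with subsampling. In \emph{NeurIPS}, 2018.
\bibitem{FK26} M. Feldman and A. Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387, 2026.
\bibitem{FLNSZ21} M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson and R. Zenklusen. Streaming submodular maximization under matroid constraints. arXiv:2107.07183, 2021.
\bibitem{FNSZ23} M. Feldman, A. Norouzi-Fard, O. Svensson and R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. \emph{J. ACM}, 2023.
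\bibitem{GKRS20} P. Garg, S. Kale, L. Rohwedder and O. Svensson. Robust algorithms under adversarial injections. In \emph{ICALP}, 2020.
\bibitem{Hoe63} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 1963.
\bibitem{KMZLK19} E. Kazemi, M. Mitrovic, M. Zadimoghaddam, S. Lattanzi and A. Karbasi. Submodular streaming in all its glory: Tight approximation, minimum memory and low adaptive complexity. In \emph{ICML}, 2019.
\bibitem{LRVZ21} P. Liu, A. Rubinstein, J. Vondr\'ak and J. Zhao. Cardinality constrained submodular maximization for random streams. arXiv:2111.07217, 2021.
\bibitem{NW78} G. L. Nemhauser and L. A. Wolsey. Best algorithms for approximating the maximum of a submodular set function. \emph{Math. Oper. Res.}, 1978.
\bibitem{NWF78} G. L. Nemhauser, L. A. Wolsey and M. L. Fisher. An analysis of approximations for maximizing submodular set functions I. \emph{Math. Program.}, 1978.
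\bibitem{OV11} S. Oveis Gharan and J. Vondr\'ak. Submodular maximization by simulated annealing. In \emph{SODA}, 2011.
\bibitem{Qi22} B. Qi. On maximizing sums of non-monotone submodular and linear functions. arXiv:2205.15874, 2022.
\bibitem{Von13} J. Vondr\'ak. Symmetry and approximability of submodular maximization problems. \emph{SIAM J. Comput.}, 2013.
\bibitem{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.
\end{thebibliography}

\appendix

\section{Estimating the Optimal Value}\label{app:tau}

Here we remove the two assumptions of Section~\ref{sec:alg} and prove Theorem~\ref{thm:main}. Suppose first that $k\geq h^4$. Following~\cite{BMKK14}, Algorithm~\ref{alg:guess} runs a copy of Algorithm~\ref{alg:main} for every plausible value of $\tau$. Following~\cite{KMZLK19}, it also raises its lower bound $\mu$ on $f(OPT)$ using the sets that it has found, which saves a logarithmic factor in the memory.

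\begin{algorithm}[ht]
\caption{\texttt{Tree of Sieves without an Estimate} $(h)$}\label{alg:guess}
\DontPrintSemicolon
Let $\mu\gets f(\varnothing)$ and $T\gets\varnothing$.\;
\For{each arriving element $u$}{
 Let $\mu\gets\max\{\mu,f(\{u\})\}$ and $T\gets\{2^i: i\in\mathbb{Z},\ \mu\leq2^i\leq hk\mu\}$.\;
 Delete the copies of Algorithm~\ref{alg:main} whose $\tau$ left $T$, and start a copy for each $\tau$ that joined $T$.\label{line:copies}\;
 Pass $u$ to every copy.\;
 \lFor{each bucket $B$ of each copy}{let $\mu\gets\max\{\mu,f(B)\}$.}
}
Run every copy from Line~\ref{line:post} of Algorithm~\ref{alg:main} to its end.\;
\Return the best of their outputs, or $\varnothing$ if $T=\varnothing$.
\end{algorithm}

\begin{observation}\label{obs:guess-space}
Algorithm~\ref{alg:guess} uses $O(h^2Mk)$ words and $2^{\poly(h)}\cdot\poly(n)$ time.
\end{observation}
\begin{proof}
There are at most $1+\log_2(hk)$ copies at any time, which gives the time bound. Right after Line~\ref{line:copies}, every bucket $B$ in the copy of $\tau$ obeys $|B|\cdot\tau/(hk)\leq f(B)\leq\mu$, where the first inequality follows from~\eqref{eq:lower}. Since $T$ consists of powers of $2$ that are at least $\mu$, the total size of the buckets is at most
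\[
 hM\sum_{\tau\in T}\frac{hk\mu}\tau\leq2h^2Mk\enspace.
\]
The trees themselves, and the insertions of the current element, take $O(hM|T|)=O(h^2Mk)$ additional words. After the stream, the copies are completed one at a time, each within the memory bound of Observation~\ref{obs:space}.
\end{proof}

\begin{lemma}\label{lem:guess}
The expected value of the output of Algorithm~\ref{alg:guess} is at least $\frac49(1-9/h)\cdot f(OPT)$.
\end{lemma}
\begin{proof}
We may assume $f(OPT)>0$. Let $\hat\tau$ be the power of $2$ in the range $[f(OPT),2f(OPT))$. Buckets are feasible sets, so $\mu\leq f(OPT)\leq\hat\tau$ at all times. When $T$ is updated for the last time, $\mu$ is at least the value of every set of size at most $1$. Then~\eqref{eq:upper} gives $f(OPT)\leq k\mu$, and so $\hat\tau\leq hk\mu$. Thus, $\hat\tau$ joins $T$ at some point, and it never leaves because $\mu$ only grows.

If an element $u$ is not passed to the copy of $\hat\tau$, then $\hat\tau>hk\mu\geq hk\cdot f(\{u\})$ when $T$ is updated upon its arrival. All the marginal contributions of $u$ are then below $\hat\tau/(hk)$, which is the smallest threshold of this copy. So the copy would have rejected $u$ anyway. It therefore ends in the same state as an execution of Algorithm~\ref{alg:main} on the whole stream, and Proposition~\ref{prop:known} applies to it.
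\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=\lceil30/\eps\rceil$. If $k\geq h^4$, we run Algorithm~\ref{alg:guess}. By Lemma~\ref{lem:guess}, its approximation ratio is at most
\[
 \frac94\cdot\frac h{h-9}=\frac94+\frac{81}{4(h-9)}\leq\frac94+\eps\enspace,
\]
and Observation~\ref{obs:guess-space} bounds its time and memory.

If $k<h^4$, we use Theorem~1 of~\cite{AEFNS22}. Given $\eps'\in(0,1]$ and an offline algorithm that obtains an $\alpha$ fraction of the optimum in nearly linear space, this theorem provides a single pass algorithm that obtains an $\alpha/(1+\alpha)-\eps'$ fraction of the optimum. For constant $\alpha$, it stores $O(k/\eps'^2)$ elements, and it runs in polynomial time apart from calls to the offline algorithm on stored elements. We take exhaustive search, so $\alpha=1$, and $\eps'=1/18$. This gives a $9/4$-approximation that stores $O(k)$ elements and runs in $2^{O(k)}\cdot\poly(n)\leq2^{O(h^4)}\cdot\poly(n)$ time.
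\end{proof}

\section{The Offline Algorithm}\label{app:offline}

This appendix proves Proposition~\ref{prop:offline}. The change of variables and the ordered comparison of coordinates used below are due to Aggarwal and Lu~\cite[Lemma~4.1]{AL26} (see also~\cite{AD26}), and the three chains of vectors go back to the analysis of double greedy~\cite{BFNS15}. We claim no novelty for the argument.

Identify the ground set of $g$ with $\{1,\dots,d\}$. The \emph{multilinear extension} $G(x)$ is the expected value of $g$ on a random set containing each $i$ independently with probability $x_i$. It is non-negative and affine in every coordinate. By submodularity, its partial derivatives obey $\partial_iG(x)\geq\partial_iG(y)$ whenever $x\leq y$.

Given $v\in[0,1]^d$, define $z=z(v)$ and $w$ by
\[
 z_i=\frac{v_i}{1+v_i}\qquad\text{and}\qquad w_i=v_i(1-v_i)\in[0,1/4]\enspace.
\]
Sort the coordinates by $w_i$, breaking ties by index. To simplify the notation, we renumber them so that $w_1\leq\dots\leq w_d$. For $0\leq i\leq d$, let $x^i=(z_1,\dots,z_i,0,\dots,0)$ and $y^i=(z_1,\dots,z_i,1,\dots,1)$. Define a vector $\Gamma(v)$ by
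\[
 \Gamma_i(v)=(1-z_i)\cdot\partial_iG(x^{i-1})+z_i\cdot\partial_iG(y^{i-1})\enspace.
\]

\begin{lemma}\label{lem:linear}
For every $v\in[0,1]^d$ and every set $O$ with characteristic vector $o=\one_O$,
\[
 g(O)+g(\varnothing)-\tfrac94\,G(z(v))\leq\langle\Gamma(v),o-v\rangle\enspace.
\]
\end{lemma}
\begin{proof}
Write $A_i=\partial_iG(x^{i-1})$ and $B_i=\partial_iG(y^{i-1})$, and let $o^i=(z_1,\dots,z_i,o_{i+1},\dots,o_d)$. Since $x^{i-1}\leq o^{i-1}\leq y^{i-1}$, we have $A_i\geq\partial_iG(o^{i-1})\geq B_i$. Checking the cases $o_i=1$ and $o_i=0$ separately gives
\[
 G(o^{i-1})-G(o^i)=(o_i-z_i)\cdot\partial_iG(o^{i-1})\leq o_i\Gamma_i(v)-z_iB_i\enspace.
\]
Telescoping along the vectors $o^i$ and along the vectors $x^i$, we get
\begin{equation}\label{eq:two}
 g(O)-G(z)\leq\langle\Gamma(v),o\rangle-\sum_iz_iB_i
 \qquad\text{and}\qquad
 g(\varnothing)-G(z)=-\sum_iz_iA_i\enspace.
\end{equation}
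Along the vectors $y^i$ we sum by parts. With $w_0=0$, the order of the coordinates and the non-negativity of $G$ imply
\begin{align}
 -\sum_iw_i(1-z_i)B_i&=\sum_iw_i\big[G(y^i)-G(y^{i-1})\big]\nonumber\\
 &=w_d\,G(z)-\sum_i(w_i-w_{i-1})\,G(y^{i-1})\leq\frac{G(z)}4\enspace.\label{eq:three}
\end{align}
Combining~\eqref{eq:two} and~\eqref{eq:three} yields
\[
 g(O)+g(\varnothing)-\tfrac94G(z)\leq\langle\Gamma(v),o\rangle-\sum_i\Big[z_iA_i+\big(z_i-w_i(1-z_i)\big)B_i\Big]\enspace.
\]
Since $z_i=v_i(1-z_i)$ and $z_i-w_i(1-z_i)=v_iz_i$, the $i$-th term of the last sum equals $v_i\Gamma_i(v)$.
\end{proof}

To make the right side of Lemma~\ref{lem:linear} small on average, we use online gradient ascent~\cite{Zin03}.

\begin{proof}[Proof of Proposition~\ref{prop:offline}]
If $\kappa=0$ or $d=0$, returning $\varnothing$ suffices. Otherwise, let $\mu$ be the largest value of a set of size at most $1$. By~\eqref{eq:upper}, $g$ takes values in $[0,d\mu]$, so we may assume $\mu>0$. It is enough to prove the guarantee for a set $O$ that maximizes $g$ subject to $|O|\leq\kappa$. For this set, $\mu\leq g(O)$. Let $o=\one_O$.

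Each derivative in $\Gamma(v)$ is the expected marginal contribution of an element to a random set. Replacing it with a single sample gives an unbiased estimate $\hat\Gamma$ of $\Gamma(v)$, which takes $O(d)$ queries and obeys $\|\hat\Gamma\|_2^2\leq d^3\mu^2$.

Let $\Pi$ be the Euclidean projection onto $\mathcal{P}=\{v\in[0,1]^d:\|v\|_1\leq\kappa\}$. It subtracts a common number $\lambda\geq0$ from all the coordinates and clips them to $[0,1]$, and $\lambda$ can be found by sorting. Set $J=h^2d^4$, $\eta=1/(hd^3\mu)$ and $v^1=0$. For $t=1,\dots,J$, let $v^{t+1}=\Pi(v^t+\eta\hat\Gamma^t)$, where $\hat\Gamma^t$ is a fresh estimate of $\Gamma(v^t)$. Since $o\in\mathcal{P}$,
\[
 \|v^{t+1}-o\|_2^2\leq\|v^t-o\|_2^2-2\eta\langle\hat\Gamma^t,o-v^t\rangle+\eta^2d^3\mu^2\enspace.
\]
Summing over $t$ and taking expectations gives
\[
 \frac1J\sum_{t=1}^J\E\big[\langle\Gamma(v^t),o-v^t\rangle\big]\leq\frac d{2\eta J}+\frac{\eta d^3\mu^2}2=\frac\mu h\leq\frac{g(O)}h\enspace.
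\]

The algorithm picks $t\in\{1,\dots,J\}$ uniformly in advance, runs until it reaches $v^t$, and sets $z=z(v^t)$. By Lemma~\ref{lem:linear},
\[
 \E[G(z)]\geq\frac49\Big[\Big(1-\frac1h\Big)g(O)+g(\varnothing)\Big]\geq\frac49\Big(1-\frac1h\Big)\big[g(O)+g(\varnothing)\big]\enspace.
\]
Since $0\leq z\leq v^t$, we have $z\in\mathcal{P}$. Randomized pipage rounding~\cite{CCPV11,CVZ10} turns any $z\in\mathcal{P}$ into a random set $X$ with $|X|\leq\kappa$ and $\E[g(X)]\geq G(z)$, for every submodular $g$. Under a cardinality constraint it takes linear time and space. The algorithm returns this set $X$. It keeps only a constant number of vectors at any time, and so it uses $O(d)$ words.
\end{proof}

\end{document}
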